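\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\aaa}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Diag}{\mathrm{Diag}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
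\newcommand{\dev}{\mathrm{dev}}
\newcommand{\hol}{\mathrm{hol}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\red}{\mathrm{red}}

\title[Uniform sharpness, openness, and completeness]{Uniform sharpness, openness, and completeness for homogeneous spaces of reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected real linear reductive Lie group and $H$ any closed subgroup. We prove that a properly discontinuous and cocompact action of a discrete subgroup of $G$ on $G/H$ keeps both properties under small deformations, and is sharp with constants that do not depend on the deformation. This strengthens the Sharpness Theorem of Kassel and Tholozan and proves their openness conjecture in arbitrary real corank. We also give criteria for a closed manifold locally modeled on $G/H$ to be complete. They show that if $G/H$ has an invariant volume, then a nonempty open subset divided by a discrete group is all of $G/H$. For $G/H$ of reductive type with finite fundamental group, they show that completeness depends only on the homotopy type of the manifold. Finally, we prove the conjecture of Kassel and Tholozan on the reductive part of a group acting properly discontinuously and cocompactly.
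\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Compact quotients and sharpness}

Throughout, $G$ is a noncompact connected real linear reductive Lie group, $H$ is a closed subgroup, and $X=G/H$. A \emph{compact quotient} of $X$ is an orbifold $\Gamma\backslash X$, where $\Gamma$ is a discrete subgroup of $G$ whose action on $X$ is properly discontinuous and cocompact. The best studied spaces $X$ are those \emph{of reductive type}, for which $H$ has finitely many components and is preserved by a Cartan involution of $G$. See \cite{KT,KMT} for the current state of the existence problem.

If $H$ is noncompact, then discreteness of $\Gamma$ does not imply proper discontinuity. Let $\mu:G\to\aaa^+$ be a Cartan projection. Benoist \cite{Ben96} and Kobayashi \cite{Kob96} showed that the action is properly discontinuous exactly when $\mu(\gamma)$ drifts away from $\mu(H)$ as $\gamma$ goes to infinity in $\Gamma$. Kassel and Kobayashi \cite{KK16} called the action \emph{sharp} if the drift is at least linear in $\Vert\mu(\gamma)\Vert$, and conjectured that this is always so for compact quotients. Their conjecture was proved in the following form, where $|\cdot|$ denotes word length for a compact generating set.

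\begin{fact}[{Kassel--Tholozan \cite[Th.\,1.5]{KT}}]\label{fact:KT}
If a discrete subgroup $\Gamma$ of $G$ acts properly discontinuously and cocompactly on $G/H$, then it is finitely generated and there are $c,c'>0$ such that $\Vert\mu(\gamma)-\mu(h)\Vert\geq c\,|\gamma|-c'$ for all $\gamma\in\Gamma$ and $h\in H$.
\end{fact}

\subsection{Uniform sharpness and openness}

Our main result is that this inequality holds on a whole neighborhood of the inclusion in $\Hom(\Gamma,G)$.

\begin{theorem}\label{thm:main}
Let $H$ be any closed subgroup of $G$, and $\Gamma$ a discrete subgroup of $G$ acting properly discontinuously and cocompactly on $G/H$. Then $\Gamma$ is finitely generated, $H$ is compactly generated, and there are a neighborhood $\mathcal U\subset\Hom(\Gamma,G)$ of the inclusion and constants $c,c'>0$ such that every $\rho\in\mathcal U$ has the following properties.
\begin{enumerate}
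\item The representation $\rho$ is faithful and discrete, and a diffeomorphism of $G/H$ conjugates the action of $\Gamma$ to its action through $\rho$. In particular, $\rho(\Gamma)$ acts properly discontinuously and cocompactly on $G/H$.
\item For all $\gamma\in\Gamma$ and $h\in H$,
\[\Vert\mu(\rho(\gamma))-\mu(h)\Vert\ \geq\ c\,(|\gamma|+|h|)-c' .\]
\end{enumerate}
\end{theorem}

The proof does not use Fact~\ref{fact:KT}. It also allows $\Gamma$ to be nondiscrete, and $H$ to be deformed together with $\Gamma$ (Theorem~\ref{thm:general}).

For $G/H$ of reductive type, Theorem~\ref{thm:main} proves the openness conjecture \cite[Conj.\,1.7]{KT}; see also \cite[\S\,5]{KaKo} on this stability problem. The first results in this direction concerned deformations of standard quotients \cite{Ghy95,Kob98,Kas12} and quotients of group manifolds of real rank one \cite{GK17,GGKW}. To our knowledge, the most general earlier result is \cite[Th.\,1.9]{KT}, which treats the case where $\mu(H)$ is cut out by the Weyl group orbit of a hyperplane. For reductive $H$ this means $\mathrm{rank}_\R\,G-\mathrm{rank}_\R\,H=1$. In that case $\Gamma$ is word hyperbolic, and openness is deduced from the openness of Anosov representations. In higher corank $\Gamma$ need not be hyperbolic, and our method is different.

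\subsection{Completeness}

A \emph{$(G,X)$-structure} on a closed connected manifold $M$ is given by a homomorphism $\hol:\pi_1(M)\to G$ and a $\hol$-equivariant local diffeomorphism $\dev:\widetilde M\to X$. It is \emph{complete} if $\dev$ is a covering. As noted in \cite[Rem.\,1.8]{KT}, behind the openness conjecture lies the following analogue of the Markus conjecture.

\begin{conjecture}\label{conj:complete}
If $X$ is of reductive type, then all $(G,X)$-structures on closed manifolds are complete.
\end{conjecture}

This is known for Lorentzian spaces of constant curvature, by Klingler's extension \cite{Kli96} of Carri\`ere's theorem on flat manifolds \cite{Car89}. It is open for the group manifold $\SL(2,\C)$, where it arises in the classification of holomorphic Riemannian threefolds \cite{Ghy95,DZ09}.

We do not prove Conjecture~\ref{conj:complete} in full. We prove it under any one of several extra assumptions, which are dynamical, measure-theoretic, or topological. When $H$ has finitely many components, we choose maximal compact subgroups $K_H\subset K$ of $H$ and $G$, and set $\mathtt d=\dim(K/K_H)$.

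\begin{theorem}\label{thm:criteria}
Let $\Gamma$ be a group acting smoothly, properly discontinuously and cocompactly on a connected manifold $N$. Let $\hol:\Gamma\to G$ be a homomorphism and $\dev:N\to X$ a $\hol$-equivariant local diffeomorphism. The following are equivalent:
\begin{enumerate}
\item[(1)] $\dev$ is a finite covering;
\item[(2)] $\Gamma$ acts properly discontinuously on $X$ through $\hol$;
\item[(3)] there is one point $y\in\dev(N)$ such that, for every compact $C\subset X$, the set $\{\gamma\in\Gamma\mid\hol(\gamma)\cdot y\in C\}$ is finite.
\end{enumerate}
If $H$ is unimodular, then they are also equivalent to:
\begin{enumerate}
\item[(4)] the function $y\mapsto\#\,\dev^{-1}(y)$ is locally integrable on $X$.
\end{enumerate}
If $H$ has finitely many components, then $N$ has the homotopy type of a connected manifold of dimension $\mathtt d$, and \textup{(1)--(3)} are also equivalent to:
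\begin{enumerate}
\item[(5)] $H_{\mathtt d}(N;\Z/2\Z)\neq 0$.
\end{enumerate}
\end{theorem}

Both extra hypotheses on $H$ hold when $X$ is of reductive type. What remains of Conjecture~\ref{conj:complete} is therefore the case where the multiplicity of the developing map is not locally integrable, even on the holonomy cover. Our arguments do not exclude incomplete structures of this kind.

\subsection{Application 1: divisible domains}

In Fact~\ref{fact:KT} and Theorem~\ref{thm:main}, the action is assumed to be proper and cocompact on all of $G/H$. When there is an invariant volume, any nonempty open subset is enough.

\begin{corollary}\label{cor:kleinian}
Suppose that $H$ is unimodular. If a discrete subgroup $\Gamma$ of $G$ preserves a nonempty open set $\Omega\subset G/H$ and acts properly discontinuously and cocompactly on it, then $\Omega=G/H$. In particular, the conclusions of Theorem~\ref{thm:main} hold for $\Gamma$.
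\end{corollary}

In other words, closed \emph{Kleinian} manifolds modeled on $G/H$ are complete. This covers all spaces of reductive type, for instance all semisimple group manifolds and the pseudo-Riemannian hyperbolic spaces of every signature. The hypothesis on $H$ cannot be dropped: a cocompact Fuchsian subgroup of $\SL(2,\C)$ divides a disc in the Riemann sphere.

Tholozan \cite[Th.\,3]{Tho15} proved Corollary~\ref{cor:kleinian} for group manifolds of real rank one. Analogous results for affine space, where the structure group is not reductive and our theorem does not apply, are due to Tholozan \cite{Tho15} and to Diaf, Galiay and Hanounah \cite{DGH1,DGH2}. Apart from the solvable case of \cite{DGH2}, these proofs study the shape of the boundary of $\Omega$. Ours does not.

\subsection{Application 2: completeness is a homotopy invariant}

Condition (5) of Theorem~\ref{thm:criteria} does not involve the geometric structure. This gives the following.

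\begin{corollary}\label{cor:homotopy}
Suppose that $H$ has finitely many components and that $\pi_1(X)$ is finite. A $(G,X)$-structure on a closed manifold $M$ is complete if and only if $H_{\mathtt d}(\widetilde M;\Z/2\Z)\neq0$. In particular, if $M$ is homotopy equivalent to a closed manifold with a complete $(G,X)$-structure, then every $(G,X)$-structure on $M$ is complete.
\end{corollary}

For group manifolds of real rank one, it was known that the complete structures on $M$ form a union of components of the deformation space \cite[Cor.\,4]{Tho15}. Under the hypotheses of Corollary~\ref{cor:homotopy}, as soon as there is one such component there are no components of incomplete structures. This applies to $X=\SL(2,\C)$ and to $X=\SO(p,q+1)_0/\SO(p,q)_0$ with $q\geq2$.

\subsection{Application 3: the reductive part}

Suppose that $G$ is the identity component of a real algebraic group. Write the Zariski closure of a subgroup $\Gamma$ as $L\ltimes U$, with $L$ reductive and $U$ unipotent, and let $\Gamma_\red$ be the projection of $\Gamma$ to $L$. The next result proves \cite[Conj.\,8.3]{KT}.

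\begin{theorem}\label{thm:red}
Let $G/H$ be of reductive type, and let $\Gamma$ be a discrete subgroup of $G$ acting properly discontinuously and cocompactly on $G/H$. Then $\Gamma\to\Gamma_\red$ is an isomorphism, and $\Gamma_\red$ is discrete and acts properly discontinuously and cocompactly on $G/H$.
\end{theorem}

\subsection{Method and organization of the paper}

Two ideas come from \cite[\S\,3]{KT}. One is to replace the action of $\Gamma$ on $G/H$ by that of $\Gamma\times H$ on $G$. The other is that cocompactness lets one approach a maximal compact orbit at a definite speed. In \cite{KT} this is done in unit steps along spacelike geodesics, which are known to exist because the manifold is a quotient of all of $G/H$.

Our starting point is an infinitesimal version that does not need completeness. The function $g\mapsto\Vert\mu(g)\Vert$ has a gradient of length one for the bi-invariant pseudo-Riemannian metric of $G$. Its gradient for an auxiliary invariant \emph{Riemannian} metric is therefore bounded below. It follows that the domain of a developing map retracts onto the preimage of $K$. In particular this preimage is connected, which is what makes openness work.

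Section~\ref{sec:reminders} fixes the setting, and Section~\ref{sec:retraction} constructs the retraction. Theorem~\ref{thm:main} is proved in Section~\ref{sec:openness}. In Section~\ref{sec:complete} we combine the retraction with a degree argument to prove Theorem~\ref{thm:criteria} and its corollaries. Section~\ref{sec:red} contains the proof of Theorem~\ref{thm:red}.

\section{Reminders and setting}\label{sec:reminders}

\subsection{Cartan decomposition}

Let $K$ be a maximal compact subgroup of $G$ and $\g=\kk\oplus\p$ the corresponding Cartan decomposition. Fix an $\Ad(G)$-invariant symmetric bilinear form $B$ on $\g$ that is negative definite on $\kk$, positive definite on $\p$, and makes these subspaces orthogonal. It defines a norm $\Vert\cdot\Vert$ on $\p$ and an invariant Riemannian metric on $S=G/K$. The space $S$ is a Hadamard manifold. We write $d_S$ for its distance, $x_0$ for the point fixed by $K$, and $K_p$ for the stabilizer of $p\in S$.

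Let $\aaa^+$ be a closed Weyl chamber in a maximal abelian subspace $\aaa$ of $\p$. The Cartan projection is defined by $g\in K\exp(\mu(g))K$ with $\mu(g)\in\aaa^+$, and
\[\Vert\mu(g)\Vert=d_S(x_0,g x_0).\]

The group $G\times G$ acts on $G$ by $(a,b)\cdot g=agb^{-1}$. It preserves the Haar measure and the bi-invariant pseudo-Riemannian metric defined by $B$. We denote by $B^*$ the dual form on $T^*G$.

\subsection{Proper and cocompact actions}\label{subsec:proper}

Manifolds and Lie groups are second countable, but may be disconnected. Let a Lie group $\Lambda$, with left Haar measure $\nu$, act smoothly, properly and cocompactly on a manifold $E$. There is a smooth compactly supported function $\chi\geq0$ on $E$ such that
\begin{equation}\label{eq:cutoff}
\int_\Lambda\chi(\lambda^{-1}z)\,d\nu(\lambda)=1\qquad\text{for all }z\in E .
\end{equation}
Indeed, take a function that is positive on a compact set meeting all orbits, and divide it by the corresponding integral. Averaging with $\chi$ produces a $\Lambda$-invariant Riemannian metric on $E$. By cocompactness this metric is complete, so closed balls for its distance $d_E$ are compact. Points in different components are at infinite distance.

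\begin{fact}[{\v{S}varc--Milnor, see \cite[Th.\,4.C.5]{CH}}]\label{fact:SM}
If $E$ is connected, then $\Lambda$ is compactly generated and each orbit map $\Lambda\to(E,d_E)$ is a quasi-isometry for the word metric.
\end{fact}

\subsection{Developing data}

\begin{definition}\label{def:datum}
A \emph{developing datum} $(\Lambda,E,\rho,D)$ consists of a Lie group $\Lambda$ acting smoothly, properly and cocompactly on a nonempty manifold $E$, a continuous homomorphism $\rho=(\rho_1,\rho_2):\Lambda\to G\times G$, and a local diffeomorphism $D:E\to G$ such that
\[D(\lambda z)=\rho_1(\lambda)\,D(z)\,\rho_2(\lambda)^{-1}\qquad\text{for all }\lambda\in\Lambda,\ z\in E.\]
\end{definition}

\begin{example}\label{ex:bundle}
Given $(\Gamma,N,\hol,\dev)$ as in Theorem~\ref{thm:criteria}, let
\[P=\{(m,g)\in N\times G\mid\dev(m)=gH\}.\]
This is a principal $H$-bundle over $N$. The group $\Gamma\times H$ acts properly and cocompactly on $P$ by $(\gamma,h)\cdot(m,g)=(\gamma m,\hol(\gamma)gh^{-1})$. With $\rho(\gamma,h)=(\hol(\gamma),h)$ and $D(m,g)=g$, we get a developing datum. The fiber $D^{-1}(g)$ is in bijection with $\dev^{-1}(gH)$. For compact $C\subset G$, the set $D^{-1}(C)$ is closed in $\dev^{-1}(CH/H)\times C$ and projects onto $\dev^{-1}(CH/H)$. Hence $D$ is proper if and only if $\dev$ is.
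\end{example}

We will use repeatedly that a local diffeomorphism from a nonempty manifold to a connected one is proper if and only if it is a finite covering.

\section{Retraction onto the preimage of a maximal compact subgroup}\label{sec:retraction}

\subsection{The displacement function}

For $p\in S$ and $g\in G$, set $f_p(g)=d_S(p,gp)$. The zero set of $f_p$ is $K_p$, and $u_p(g)=\frac12f_p(g)^2$ is a smooth function of $(p,g)$.

\begin{lemma}\label{lem:eikonal}
For every $p\in S$ we have $B^*(du_p,du_p)=f_p^2$ on $G$.
\end{lemma}

\begin{proof}
Conjugations preserve $B^*$ and permute the functions $f_p$ transitively, so we may assume $p=x_0$. Write $g=k\exp(b)$ with $k\in K$ and $b\in\p$. Then $f_p(g)=\Vert b\Vert$ and $g^{-1}x_0=\exp(-b)x_0$. Let $Y\in\g$ have component $Y_\p$ in $\p$. The first variation formula in $S$ gives
\[du_p(gY)=\frac{d}{dt}\Big|_{t=0}\ \frac12\,d_S\big(\exp(-b)x_0,\exp(tY)x_0\big)^2=B(b,Y_\p)=B(b,Y).\]
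So $du_p$ at $g$ is dual to the left translate of $b$, and $B^*(du_p,du_p)=B(b,b)=f_p(g)^2$.
\end{proof}

\subsection{The gradient flow}

Let $(\Lambda,E,\rho,D)$ be a developing datum, and fix a $\Lambda$-invariant Riemannian metric on $E$, with norm $|\cdot|$. The map $D$ transports $B^*$ to a $\Lambda$-invariant quadratic form $B_D^*$ on $T^*E$. By cocompactness there is $A>0$ such that
\begin{equation}\label{eq:A}
B_D^*(\alpha,\alpha)\leq A^2|\alpha|^2\qquad\text{for all }\alpha\in T^*E .
\end{equation}
For $p\in S$, set $F_p=f_p\circ D$ and $Z_p=D^{-1}(K_p)$. The latter is a closed submanifold of $E$ of dimension $\dim K$. We write $Z=Z_{x_0}=D^{-1}(K)$.

\begin{proposition}\label{prop:retraction}
There is a continuous map $(t,p,z)\mapsto r_p^t(z)$ from $[0,\infty]\times S\times E$ to $E$ with the following properties.
\begin{enumerate}
\item For each $p$, the family $(r_p^t)_t$ is a strong deformation retraction of $E$ onto $Z_p$. In particular, $Z_p$ is connected if $E$ is.
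\item The retraction $r_p:=r_p^\infty$ satisfies $d_E(z,r_p(z))\leq A\,F_p(z)$ for all $z\in E$.
\item If $\lambda\in\Lambda$ satisfies $\rho(\lambda)\in K_p\times K_p$, then $\lambda$ commutes with every $r_p^t$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $U_p=u_p\circ D=\frac12F_p^2$, and let $\nabla U_p$ be its Riemannian gradient. Lemma~\ref{lem:eikonal} and \eqref{eq:A} give
\begin{equation}\label{eq:loj}
|\nabla U_p|\geq A^{-1}F_p .
\end{equation}
This is an inequality of \L ojasiewicz type, and we follow the classical argument of \cite{Loj}. Let $z_t$ be the maximal trajectory of $-\nabla U_p$ with $z_0=z$. If $z\in Z_p$, then $z$ is a minimum of $U_p$ and the trajectory is constant. Otherwise $F_p(z_t)>0$ for all $t$, and \eqref{eq:loj} yields
\[\frac{d}{dt}F_p(z_t)=-\frac{|\nabla U_p(z_t)|^2}{F_p(z_t)}\leq-A^{-1}|\dot z_t|\leq-A^{-2}F_p(z_t).\]
Thus $F_p(z_t)\leq e^{-t/A^2}F_p(z)$ for $t\geq0$, and the part of the trajectory after time $t$ has length at most $A\,F_p(z_t)$. Since $E$ is complete, the trajectory exists for all $t\geq0$ and converges to a point $z_\infty\in Z_p$, with
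\[d_E(z_t,z_\infty)\leq A\,e^{-t/A^2}F_p(z).\]
Set $r_p^t(z)=z_t$ for $t\in[0,\infty]$. This is smooth in $(t,p,z)$ for finite $t$. The last estimate shows that the convergence as $t\to\infty$ is locally uniform in $(p,z)$, which proves continuity and (1). Taking $t=0$ in that estimate gives (2). An element $\lambda$ as in (3) preserves both the metric and $U_p$, hence commutes with the flow.
\end{proof}

\subsection{Properness and sharpness}

\begin{corollary}\label{cor:proper}
The map $D$ is a finite covering if and only if $Z$ is compact. In that case $\Lambda$ acts properly and cocompactly on $G$ through $\rho$, and
\begin{equation}\label{eq:sharp}
d_E(Z,\lambda Z)\leq A\,\Vert\mu(\rho_1(\lambda))-\mu(\rho_2(\lambda))\Vert\qquad\text{for all }\lambda\in\Lambda,
\end{equation}
where the left side is the infimum of the distances between points of the two sets.
\end{corollary}

\begin{proof}
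By Proposition~\ref{prop:retraction}(2),
\begin{equation}\label{eq:distZ}
d_E(z,Z)\leq A\,\Vert\mu(D(z))\Vert\qquad\text{for all }z\in E.
\end{equation}
So if $Z$ is compact, then $D$ is proper, hence a finite covering. The converse is clear. Properness and cocompactness of an action pass from $E$ to $G$ through the proper, surjective, equivariant map $D$.

Let $(a,b)=\rho(\lambda)$. Write $a=k_1\exp(\mu(a))k_2$ and $b=k_3\exp(\mu(b))k_4$ with $k_i\in K$. Since $D$ is onto, there is $z\in Z$ with $D(z)=k_2^{-1}k_4$. Then
\[D(\lambda z)=k_1\exp\big(\mu(a)-\mu(b)\big)k_3^{-1},\]
so $\Vert\mu(D(\lambda z))\Vert=\Vert\mu(a)-\mu(b)\Vert$. Applying \eqref{eq:distZ} to $\lambda z$ gives \eqref{eq:sharp}.
\end{proof}

\section{Proof of uniform sharpness and openness}\label{sec:openness}

We prove the following more general form of Theorem~\ref{thm:main}. Spaces of continuous homomorphisms carry the compact-open topology.

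\begin{theorem}\label{thm:general}
Let $\Lambda$ be a closed subgroup of $G\times G$ acting properly and cocompactly on $G$. Then $\Lambda$ is compactly generated, and there are a neighborhood $\mathcal V\subset\Hom(\Lambda,G\times G)$ of the inclusion $\iota$ and constants $c,c'>0$ such that for every $\rho=(\rho_1,\rho_2)\in\mathcal V$:
\begin{enumerate}
\item $\rho$ is injective and proper, and there is a diffeomorphism $D_\rho$ of $G$ such that $D_\rho(\lambda\cdot g)=\rho(\lambda)\cdot D_\rho(g)$ for all $\lambda\in\Lambda$ and $g\in G$;
\item $\Vert\mu(\rho_1(\lambda))-\mu(\rho_2(\lambda))\Vert\geq c\,|\lambda|-c'$ for all $\lambda\in\Lambda$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:general}]
The group $\Lambda=\Gamma\times H$ acts properly and cocompactly on $G$, by Example~\ref{ex:bundle} with $N=X$. So it is compactly generated, and so are its quotients $\Gamma$ and $H$. For a product generating set we have $|(\gamma,h)|\geq\frac12(|\gamma|+|h|)$. Apply Theorem~\ref{thm:general} to the homomorphisms $(\gamma,h)\mapsto(\rho(\gamma),h)$. The resulting diffeomorphism of $G$ commutes with right multiplication by $H$, so it descends to the required diffeomorphism of $G/H$.
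\end{proof}

\subsection{Deforming the developing map}

We first need a version of the Ehresmann--Thurston principle (see \cite{BG}). We include a proof because $\Lambda$ is not discrete.

\begin{lemma}\label{lem:ET}
Let $\Lambda$ be as in Theorem~\ref{thm:general}, and let $U\subset G$ be a relatively compact open set with $\Lambda\cdot U=G$. For $\rho$ close enough to $\iota$ there is a local diffeomorphism $D_\rho:G\to G$ with $D_\rho(\lambda\cdot g)=\rho(\lambda)\cdot D_\rho(g)$ for all $\lambda$ and $g$. It can be chosen so that $D_\rho$ tends to the identity in the $C^1$ topology, uniformly on $U$, as $\rho\to\iota$.
\end{lemma}

\begin{proof}
View $G$ as a matrix group. The elements of $\g$ whose eigenvalues all have modulus less than $1$ form an open $\Ad(G)$-invariant set. The exponential maps it diffeomorphically onto a conjugation-invariant open neighborhood $O$ of $1$ in $G$. The inverse $\log:O\to\g$ commutes with conjugation.

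Take $\chi$ as in \eqref{eq:cutoff} for the action of $\Lambda$ on $G$, and define
\[\Phi_\rho(y,z)=\int_\Lambda\chi(\lambda^{-1}\cdot y)\,\log\Big(z^{-1}\,\big(\rho(\lambda)\lambda^{-1}\cdot y\big)\Big)\,d\nu(\lambda)\ \in\g\]
for those $(y,z)\in G\times G$ such that the argument of $\log$ lies in $O$ whenever $\lambda^{-1}\cdot y$ is in the support of $\chi$. By left invariance of $\nu$, for all $\lambda\in\Lambda$,
\begin{equation}\label{eq:Phi}
\Phi_\rho(\lambda\cdot y,\rho(\lambda)\cdot z)=\Ad(\rho_2(\lambda))\,\Phi_\rho(y,z).
\end{equation}
Moreover $\Phi_\iota(y,z)=\log(z^{-1}y)$.

Fix a compact symmetric neighborhood $V\subset O$ of $1$. When $y$ stays in a compact set, only a compact set of elements $\lambda$ contributes to the integral. Therefore, for $\rho$ near $\iota$, the map $\Phi_\rho$ is defined and smooth on a fixed neighborhood of $\{(y,z)\mid y\in\overline U,\ z\in yV\}$, and it converges there to $\Phi_\iota$ in the $C^1$ topology as $\rho\to\iota$. For fixed $y$, the map $\Phi_\iota(y,\cdot)$ is an embedding near $yV$ that vanishes at $y$. By the implicit function theorem and compactness, for $\rho$ near $\iota$ and $y\in U$ the equation $\Phi_\rho(y,z)=0$ has a unique solution $z=D_\rho(y)$ in $yV$. This solution is smooth in $y$ and converges uniformly to the identity in the $C^1$ topology. In particular $D_\rho$ is a local diffeomorphism on $U$ for $\rho$ near $\iota$.

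If $y$ and $\lambda\cdot y$ both lie in $U$, then $\lambda$ lies in a fixed compact set. So for $\rho$ near $\iota$, uniformly in such $(\lambda,y)$, the point $\rho(\lambda)\cdot D_\rho(y)$ belongs to $(\lambda\cdot y)V$. By \eqref{eq:Phi} and uniqueness it equals $D_\rho(\lambda\cdot y)$. Hence the formula $D_\rho(\lambda\cdot y)=\rho(\lambda)\cdot D_\rho(y)$ consistently extends $D_\rho$ to an equivariant local diffeomorphism on $\Lambda\cdot U=G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}

Let $E=G$ with the given action of $\Lambda$, and fix a $\Lambda$-invariant Riemannian metric on $E$. By Fact~\ref{fact:SM}, the group $\Lambda$ is compactly generated. Let $W=\{g\in G\mid\Vert\mu(g)\Vert\leq1\}$. Choose a compact set $C\supset W$ with $\Lambda\cdot C=G$, and apply Lemma~\ref{lem:ET} to a relatively compact open set $U\supset C$. For $\rho$ near $\iota$ we obtain a developing datum $(\Lambda,E,\rho,D_\rho)$.

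The forms $B^*_{D_\rho}$ are $\Lambda$-invariant and converge uniformly on $C$ as $\rho\to\iota$. So \eqref{eq:A} holds with a constant $A$ independent of $\rho$ near $\iota$.

\medskip
\noindent\emph{The set $Z_\rho=D_\rho^{-1}(K)$ is contained in $W$.} For $\rho$ near $\iota$ we have $\Vert\mu(D_\rho(g))\Vert\geq\frac12$ whenever $\Vert\mu(g)\Vert=1$. Thus $Z_\rho$ does not meet the level set $\{\Vert\mu\Vert=1\}$. By \eqref{eq:distZ}, the distance from $1\in E$ to $Z_\rho$ is at most $A\Vert\mu(D_\rho(1))\Vert$, which tends to $0$ as $\rho\to\iota$. Thus $Z_\rho$ meets $\{\Vert\mu\Vert<1\}$. By Proposition~\ref{prop:retraction}(1), the set $Z_\rho$ is connected. Hence $Z_\rho\subset W$.

\medskip
\noindent\emph{Proof of \textup{(1)}.} The closed set $Z_\rho$ is now compact, so $D_\rho$ is a finite covering by Corollary~\ref{cor:proper}. For $\rho$ near $\iota$, the map $D_\rho$ is injective on $W$, since it is $C^1$-close to the identity on a neighborhood of this compact set. As $D_\rho^{-1}(1)\subset Z_\rho\subset W$, the covering has one sheet, and $D_\rho$ is a diffeomorphism. The action of $\Lambda$ on $G$ through $\rho$ is proper, so $\rho$ is a proper map.

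An element of $\ker\rho$ acts trivially on $E$, because $D_\rho$ is injective. So $\ker\rho$ lies in the stabilizer of $1\in E$, a compact group independent of $\rho$. On this stabilizer $\rho$ is uniformly close to $\iota$. Therefore $\ker\rho$ is a subgroup of $G\times G$ contained in an arbitrarily small neighborhood of the identity. Lie groups have no small subgroups, so $\ker\rho$ is trivial for $\rho$ near $\iota$.

\medskip
\noindent\emph{Proof of \textup{(2)}.} Both $Z_\rho$ and the point $1$ lie in $W$. By \eqref{eq:sharp},
\[d_E(1,\lambda\cdot1)\leq A\,\Vert\mu(\rho_1(\lambda))-\mu(\rho_2(\lambda))\Vert+2\operatorname{diam}_E(W).\]
The left side does not depend on $\rho$. By Fact~\ref{fact:SM} it is at least $c_0|\lambda|-c_0'$ for some $c_0,c_0'>0$. This proves (2), with constants independent of $\rho$.\qed

\section{Completeness criteria}\label{sec:complete}

\subsection{One proper orbit is enough}

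Proposition~\ref{prop:retraction} provides a retraction for every point of $S$. We now let this point vary and apply the Brouwer degree.

\begin{proposition}\label{prop:orbit}
Let $(\Lambda,E,\rho,D)$ be a developing datum with $E$ connected. Suppose that for some $y\in E$ the map $\lambda\mapsto D(\lambda y)$ from $\Lambda$ to $G$ is proper. Then $D$ is a finite covering.
\end{proposition}

\begin{proof}
Let $g_0=D(y)$. Replacing $D$ by $g_0^{-1}D$ and $\rho_1$ by $g_0^{-1}\rho_1g_0$, we may assume that $D(y)=1$. Then $y\in Z_p$ for every $p\in S$.

For $z\in E$, let $\varphi(z)\in S$ be the barycenter of the points $\rho_2(\lambda)x_0$ for the compactly supported probability measure $\chi(\lambda^{-1}z)\,d\nu(\lambda)$, with $\chi$ as in \eqref{eq:cutoff}. The map $\varphi:E\to S$ is continuous and satisfies $\varphi(\lambda z)=\rho_2(\lambda)\varphi(z)$. Consider the closed set
\[T=\{w\in E\mid D(w)\varphi(w)=\varphi(w)\},\]
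which contains $y$.

\medskip
\noindent\emph{The set $T$ is compact.} Let $C\subset E$ be compact with $\Lambda C=E$, and write $w\in T$ as $w=\lambda v$ with $v\in C$. The equation defining $T$ becomes
\[\rho_1(\lambda)D(v)\varphi(v)=\rho_2(\lambda)\varphi(v).\]
So the element $D(\lambda^{-1}y)=\rho_1(\lambda)^{-1}\rho_2(\lambda)$ sends $\varphi(v)$ to $D(v)\varphi(v)$. Both points stay in a compact subset of $S$, and $G$ acts properly on $S$. Hence $D(\lambda^{-1}y)$ stays in a compact subset of $G$. By hypothesis $\lambda$ then stays in a compact subset of $\Lambda$, and the claim follows.

\medskip
\noindent\emph{Every point of $E$ is sent into $T$ by some $r_p$ with $p\in\varphi(T)$.} Identify $S$ with $\R^n$ by a homeomorphism. For $z\in E$, define $\theta_z:\R^n\to\R^n$ by
\[\theta_z(p)=p-\varphi(r_p(z)).\]
This is continuous in $(z,p)$ by Proposition~\ref{prop:retraction}. Suppose that $\theta_z(p)=0$ and let $w=r_p(z)$. Then $\varphi(w)=p$, and $D(w)p=p$ because $w\in Z_p$. So $w\in T$ and $p\in\varphi(T)$.

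Let $\mathcal B\subset\R^n$ be an open ball containing the compact set $\varphi(T)$. No $\theta_z$ vanishes on $\partial\mathcal B$. Since $E$ is connected, the Brouwer degree $\deg(\theta_z,\mathcal B,0)$ does not depend on $z$. We have $r_p(y)=y$ for all $p$, so $\theta_y(p)=p-\varphi(y)$, with $\varphi(y)\in\mathcal B$. The degree is therefore $1$, and every $\theta_z$ has a zero. This proves the claim.

\medskip
Let $R=\max_{p\in\varphi(T)}d_S(x_0,p)$. Given $z\in E$, take $p$ as in the second claim. Proposition~\ref{prop:retraction}(2) gives
\[d_E(z,T)\leq A\,d_S(p,D(z)p)\leq A\big(\Vert\mu(D(z))\Vert+2R\big).\]
As $T$ is compact, $D$ is proper.
\end{proof}

\subsection{Finite volume yields proper orbits}

The next statement is an unfolding argument of Borel--Cantelli type; compare the measurably proper actions of Margulis \cite{Mar97}. It is the only step in the proof of Theorem~\ref{thm:criteria} that uses unimodularity.

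\begin{proposition}\label{prop:volume}
Let $(\Lambda,E,\rho,D)$ be a developing datum. Suppose that $\Lambda$ is unimodular and that $g\mapsto\#D^{-1}(g)$ is locally integrable on $G$. Then there is $y\in E$ such that $\lambda\mapsto D(\lambda y)$ is proper.
\end{proposition}

\begin{proof}
Let $m$ be the smooth measure on $E$ obtained by pulling back the Haar measure of $G$. It is $\Lambda$-invariant, and by hypothesis $m(D^{-1}(C))<\infty$ for every compact $C\subset G$. Choose a relatively compact open set $U\subset E$ with $\Lambda U=E$. The set $Q=\{\lambda\mid\lambda\overline U\cap\overline U\neq\emptyset\}$ is compact. If $z\in\lambda_0U$, then $\{\lambda\mid z\in\lambda U\}\subset\lambda_0Q$, so this set has measure at most $\nu(Q)$.

For $y\in E$ and compact $C\subset G$, let $\Lambda(y,C)=\{\lambda\mid D(\lambda y)\in C\}$. By Tonelli's theorem and the invariance of $m$,
\begin{align*}
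\int_U\nu(\Lambda(y,C))\,dm(y)&=\int_\Lambda m\big(\lambda U\cap D^{-1}(C)\big)\,d\nu(\lambda)\\
&=\int_{D^{-1}(C)}\nu\{\lambda\mid z\in\lambda U\}\,dm(z)\ \leq\ \nu(Q)\,m(D^{-1}(C)).
\end{align*}
Using a countable exhaustion of $G$, we find $y\in U$ such that $\nu(\Lambda(y,C))<\infty$ for all compact $C$.

Suppose that one of the closed sets $\Lambda(y,C)$ is not compact. Let $V$ be a compact neighborhood of the identity in $\Lambda$. We can choose inductively $\lambda_1,\lambda_2,\dots\in\Lambda(y,C)$ such that the sets $V\lambda_i$ are pairwise disjoint. They are all contained in $\Lambda(y,\rho(V)\cdot C)$. Since $\nu$ is also right invariant, they all have measure $\nu(V)>0$. This contradicts the choice of $y$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:criteria}}

The implications (1)$\Rightarrow$(2)$\Rightarrow$(3) and (1)$\Rightarrow$(4) are immediate. For the others we use the datum $(\Gamma\times H,P,\rho,D)$ of Example~\ref{ex:bundle}.

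Since $N$ is connected, $H$ permutes the components of $P$ transitively. Let $E$ be one of them, and $\Lambda$ its stabilizer in $\Gamma\times H$. This is an open subgroup, and $\Lambda\backslash E$ is homeomorphic to $\Gamma\backslash N$. So $(\Lambda,E,\rho|_\Lambda,D|_E)$ is again a developing datum. We make the following observation.
\begin{itemize}
\item[$(*)$] If $D|_E$ is a finite covering and some fiber of $\dev$ is finite, then (1) holds.
\end{itemize}
Indeed, translating by $H$, we see that $D$ is a finite covering on every component of $P$. So every component meets every fiber of $D$. One of these fibers is finite, so $P$ has finitely many components. Hence $D$ is proper, and so is $\dev$.

\medskip
\noindent(3)$\Rightarrow$(1). Choose $(m_0,g_0)\in P$ with $g_0H=y$, and let $E$ be its component. If $\hol(\gamma)g_0h^{-1}$ stays in a compact subset of $G$, then $\gamma$ stays in a finite set by (3), and so $h$ stays in a compact set. By Proposition~\ref{prop:orbit}, the map $D|_E$ is a finite covering.

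Let $C\subset N$ be compact with $\Gamma C=N$. If $\gamma C$ meets $\dev^{-1}(y)$, then $\hol(\gamma^{-1})\cdot y\in\dev(C)$, which happens for only finitely many $\gamma$. So the closed discrete set $\dev^{-1}(y)$ is finite, and we conclude by $(*)$.

\medskip
\noindent(4)$\Rightarrow$(1). Suppose that $H$ is unimodular. Then so are $\Gamma\times H$ and its open subgroup $\Lambda$. The function $\#D^{-1}(g)=\#\dev^{-1}(gH)$ is locally integrable on $G$, because $G\to X$ is a submersion. By Propositions \ref{prop:volume} and~\ref{prop:orbit}, the map $D|_E$ is a finite covering. Almost every fiber of $\dev$ is finite, so $(*)$ applies.

\medskip
\noindent(1)$\Leftrightarrow$(5). Suppose that $H$ has finitely many components and that $K_H\subset K$. By the Cartan--Iwasawa--Malcev theorem, $H/K_H$ is contractible. So the fiber bundle $P/K_H\to N$ is a homotopy equivalence. Apply Proposition~\ref{prop:retraction} to the whole of $P$, with $p=x_0$. By part (3) of that proposition, the deformation retraction onto $Z=D^{-1}(K)$ commutes with $K_H$. Hence
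\[N\simeq P/K_H\simeq Z/K_H .\]
The compact group $K_H$ acts freely on $Z$, so $Z/K_H$ is a manifold without boundary of dimension $\mathtt d$. It is connected because $N$ is. Its homology in degree $\mathtt d$ with coefficients in $\Z/2\Z$ is thus nonzero exactly when it is compact, that is, when $Z$ is compact. By Corollary~\ref{cor:proper} and Example~\ref{ex:bundle}, this is equivalent to (1).\qed

\subsection{Proof of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:kleinian}]
Let $N$ be a component of $\Omega$. Its stabilizer in $\Gamma$ acts properly discontinuously and cocompactly on $N$, and the inclusion $N\to X$ satisfies condition (4) of Theorem~\ref{thm:criteria}. So this inclusion is a covering, and $N=X$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homotopy}]
Since $\pi_1(X)$ is finite, every connected covering of $X$ is finite. The first statement is therefore the equivalence (1)$\Leftrightarrow$(5) for $N=\widetilde M$. The second follows because homotopy equivalent manifolds have homotopy equivalent universal covers.
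\end{proof}

\section{The reductive part}\label{sec:red}

Theorem~\ref{thm:red} was reduced in \cite{KT} to a question of discreteness and faithfulness, as follows.

\begin{fact}[{\cite[Lem.\,8.4]{KT}}]\label{fact:red}
Let $G/H$ be of reductive type, and let $\Gamma$ be a discrete subgroup of $G$ acting properly discontinuously and cocompactly on $G/H$. If $\Gamma_\red$ is discrete and $\Gamma\to\Gamma_\red$ is injective, then $\Gamma_\red$ acts properly discontinuously and cocompactly on $G/H$.
\end{fact}

We settle that question by showing that conjugates of $\Gamma$ cannot collapse. As in Section~\ref{sec:complete}, the proof combines a degree argument with a volume count.

\begin{proposition}\label{prop:nocollapse}
Suppose that $H$ is unimodular, and let $\Gamma$ be a discrete subgroup of $G$ acting properly discontinuously and cocompactly on $X$. Let $(a_t)_{t\geq0}$ be a continuous path in $G$ with $a_0=1$. If the homomorphisms $\rho_t:\gamma\mapsto a_t^{-1}\gamma a_t$ converge to $\rho_\infty\in\Hom(\Gamma,G)$ as $t\to\infty$, then $\rho_\infty$ has finite kernel and discrete image.
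\end{proposition}

\begin{proof}
We must show that $\rho_\infty^{-1}(V)$ is finite for every relatively compact open set $V\subset G$. It is enough to do this for a subgroup of finite index. Since $\Gamma$ is finitely generated, Selberg's lemma allows us to assume that it is torsion-free. Then $M=\Gamma\backslash X$ is a closed connected manifold.

Let $\Gamma$ act on $X\times[0,\infty]\times X$ by $\gamma\cdot(y,t,z)=(\gamma y,t,\rho_t(\gamma)z)$. The quotient is a fiber bundle over $M\times[0,\infty]$ with fiber $X$. By the homotopy lifting property, the diagonal section over $M\times\{0\}$ extends to a global section. We obtain maps $s_t:X\to X$, jointly continuous in $t\in[0,\infty]$ and $y\in X$, such that $s_0=\mathrm{id}$ and $s_t(\gamma y)=\rho_t(\gamma)s_t(y)$.

For finite $t$, the map $a_ts_t$ commutes with $\Gamma$. It induces a self-map of $M$ that is homotopic to the identity, hence surjective. Therefore $s_t$ is surjective. Choose a compact set $C_0\subset X$ with $\Gamma C_0=X$. The set $C=\bigcup_{t\in[0,\infty]}s_t(C_0)$ is compact, and
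\[\rho_t(\Gamma)\,C=X\qquad\text{for all }t<\infty .\]
So $C$ contains a Borel fundamental domain $\mathcal D_t$ for $\rho_t(\Gamma)$.

Since $H$ is unimodular, $X$ has a $G$-invariant volume. As $\rho_t(\Gamma)$ is conjugate to $\Gamma$, we have $\vol(\mathcal D_t)=\vol(M)$. The translates $\rho_t(\gamma)\mathcal D_t$ with $\rho_t(\gamma)\in V$ are pairwise disjoint and contained in $\overline VC$. Hence
\[\#\rho_t^{-1}(V)\leq\vol(\overline VC)/\vol(M)\qquad\text{for all }t<\infty .\]
Since $V$ is open, every finite subset of $\rho_\infty^{-1}(V)$ is contained in $\rho_t^{-1}(V)$ for large $t$. So the same bound holds for $t=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:red}]
Let $L\ltimes U$ be the Zariski closure of $\Gamma$. We may assume that $U$ is nontrivial. By the Borel--Tits theorem \cite{BT}, there is a parabolic subgroup $Q$ containing $L\ltimes U$ whose unipotent radical contains $U$. The reductive group $L$ lies in a Levi factor of $Q$. Choose $a\in\g$ centralized by this Levi factor such that $\ad a$ is diagonalizable, with positive eigenvalues on the Lie algebra of the unipotent radical of $Q$. For $a_t=\exp(ta)$, we have $a_t^{-1}\ell u\,a_t\to\ell$ for all $\ell\in L$ and $u\in U$.

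The projection $\Gamma\to\Gamma_\red$ is therefore a limit $\rho_\infty$ as in Proposition~\ref{prop:nocollapse}. So $\Gamma_\red$ is discrete and the kernel $\Gamma\cap U$ is finite. This kernel is trivial, because $U$ is torsion-free. Fact~\ref{fact:red} completes the proof.
\end{proof}

\end{document}
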